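\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Spectral PMT and the Horowitz--Myers inequality]{Spectral positive mass theorem and the Horowitz--Myers inequality in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
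We prove a sharp lower bound for the spectral mass of asymptotically hyperbolic manifolds with toroidal infinity in every dimension $n\ge3$, allowing a boundary and arbitrary further ends. The mass is nonnegative if the torus is incompressible. It is at least the mass of a Horowitz--Myers soliton if the loops of the torus which become contractible form a group of rank one or two. We also determine all cases of equality.
\end{abstract}

\maketitle

\section{Introduction}

By the positive mass theorem \cite{SY,Witten}, a complete asymptotically flat manifold of nonnegative scalar curvature has nonnegative mass. There is a counterpart for manifolds asymptotic to the hyperbolic space \cite{Wang,CH,ACG}. Both results have recently been obtained in all dimensions without a spin assumption, see \cite{BHHSZ,BW,HKLZ}.

This paper concerns ends modeled on the hyperbolic cusp
\[ \bar g=r^{-2}dr^2+r^2g_T, \]
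where $(T,g_T)$ is a flat $(n-1)$-torus. Here the sign of the mass depends on the topology. Positivity and rigidity theorems were proved in \cite{CGNP,AHK,HJ,GT}. However, Horowitz and Myers \cite{HM} found metrics of negative mass on $\R^2\times\mathbb T^{n-2}$, and conjectured that these minimize the mass. Brendle and Hung \cite{BH1,BH2} proved this for $n\le7$, assuming that $n-2$ of the angular coordinates of $T$ extend over the manifold.

Chai, Chen and Pyo \cite{CCP} introduced a spectral mass for such ends. They proved its positivity on $[r_0,\infty)\times\mathbb T^2$ and asked for an extension to higher dimensions. Our goal is a theorem which covers both their result and the Horowitz--Myers inequality, with rigidity, in every dimension. We first state their definitions in dimension $n$. All data are smooth.

\begin{definition}
Let $u$ be a positive function on $(M^n,g)$ and let $0\le\gamma<2$. We write
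\[ S=R_g-2\gamma u^{-1}\Delta_gu,\qquad \cH=H+\gamma u^{-1}u_\nu, \]
where $H=\Div\nu$ is the mean curvature of a hypersurface with unit normal $\nu$. On a boundary, $\nu$ points outward. Then $\frac12S$ is the spectral scalar curvature and $\cH$ is the spectral mean curvature. We put
\[ k=\tfrac{\gamma}{2-\gamma},\qquad \kappa=n+k, \]
and call $\kappa$ the effective dimension.
\end{definition}

\begin{definition}\label{ah}
Let $(M^n,g)$ be complete and connected, possibly with boundary, and let $\bar u=r^{1/(2-\gamma)}$. We call $(M,g,u)$ asymptotically hyperbolic with toroidal infinity if there is a closed subset $\cE\cong[r_0,\infty)\times T$ of $M$, disjoint from $\partial M$, on which
\[ g=r^{-2}dr^2+r^2(g_T+r^{-\kappa}m)+Q_g,\qquad u=\bar u\,(1+r^{-\kappa}\zeta+Q_u). \]
Here $m$ is a symmetric $2$-tensor on $T$, $\zeta$ is a function on $T$, and $Q_g$, $Q_u$ and their first two covariant derivatives are $o(r^{-\kappa})$ with respect to $\bar g$. The spectral mass aspect function and the spectral mass are
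\[ \mathfrak m=\tfrac12\tr_{g_T}m+\gamma\zeta,\qquad E=\tfrac{4\kappa}{2-\gamma}\int_T\mathfrak m\,dA_{g_T}. \]
\end{definition}

Neither $M\setminus\cE$ nor $\partial M$ has to be bounded. Let
\[ \cK=\ker\big(\pi_1(T)\to\pi_1(M)\big), \]
and let $\sigma$ be the least $g_T$-length of a nonzero element of $\cK$, with $\sigma=\infty$ if $\cK=0$.

There are two models with $S=-\kappa(\kappa-1)$. The first is the cusp $(\bar g,\bar u)$, for which $E=0$. The second is given, in polar coordinates $(s,\vartheta)$ on $\R^2$ and with $y\in\R^{n-2}$, by
\begin{equation}\label{HM}
\begin{split}
g_{HM}&=ds^2+\cosh^{4/\kappa}(\tfrac{\kappa s}2)\Big(\tfrac4{\kappa^2}\tanh^2(\tfrac{\kappa s}2)\,d\vartheta^2+|dy|^2\Big),\\
u_{HM}^{2-\gamma}&=\cosh^{2/\kappa}(\tfrac{\kappa s}2).
\end{split}
\end{equation}
A \emph{Horowitz--Myers soliton} is a quotient of \eqref{HM} by a lattice of $\R^{n-2}$ acting by screw motions $(\vartheta,y)\mapsto(\vartheta+\vartheta_0,y+y_0)$. In the coordinate $r=2^{-2/\kappa}e^s$ it has $\mathfrak m=-\frac1{2\kappa}$ and $\sigma=\frac{4\pi}\kappa$. Thus both models attain equality in our main result.

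\begin{theorem}\label{main}
Let $n\ge3$ and $0\le\gamma<2$, and let $(M^n,g,u)$ be asymptotically hyperbolic with toroidal infinity. Suppose that
\begin{equation}\label{hyp}
S\ge-\kappa(\kappa-1)\ \text{ in }M,\qquad \cH\ge-(\kappa-1)\ \text{ on }\partial M,
\end{equation}
and that $\cK$ has rank at most two. Then
\begin{equation}\label{ineq}
E\ge-\frac2{2-\gamma}\Big(\frac{4\pi}{\kappa\sigma}\Big)^\kappa|T|.
\end{equation}
In particular, $E\ge0$ if $\cK=0$. If equality holds in \eqref{ineq}, then either
\begin{enumerate}[(a)]
\item $\cK=0$ and $(M,g,u)$ is isometric to $(I\times T,\bar g,\bar u)$, where $I=(0,\infty)$ or $I=[r_1,\infty)$ for some $r_1>0$; or
\item $\cK\cong\mathbb Z$, $(M,g)$ is isometric to a Horowitz--Myers soliton, and $u$ is a constant multiple of $u_{HM}$.
\end{enumerate}
For $\gamma=0$ the assertions about $u$ are omitted.
\end{theorem}

\begin{remark}
The main theorem of \cite{CCP} is the case $n=3$, $M\cong[r_0,\infty)\times\mathbb T^2$. The topological assumption of Brendle and Hung implies that $\cK$ has rank at most one. Hence the case $\gamma=0$ removes the restriction $n\le7$ from their positive energy theorem \cite{BH1} and from their rigidity theorem \cite{BH2}. They also treat weights. For $n\le7$, under their topological assumption and without boundary or further ends, their arguments give a spectral mass inequality, and \cite{BH2} contains weighted rigidity for integers $\kappa\le7$.

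The condition on $\cK$ is automatic for $n=3$. For $n=4$ it says that $\pi_1(T)$ has infinite image in $\pi_1(M)$. We prove nothing when $\cK$ has rank three or more, so for $n\ge4$ the Horowitz--Myers conjecture with no topological assumption at all is not settled here.
\end{remark}

The inequality \eqref{ineq} comes from the following spectral systolic inequality.

\begin{theorem}[{cf. \cite[Theorem 1.2]{BH1}}]\label{systolic}
Let $n\ge3$, $0\le\gamma<2$ and $u>0$. Let $(M^n,g)$ be complete and oriented, with the components of its boundary divided into $\partial_+M$ and $\partial_-M$, where $\partial_+M$ is compact. Suppose that $S\ge-\kappa(\kappa-1)$ in $M$ and $\cH\ge-(\kappa-1)$ on $\partial_-M$. Let $\Theta=(\theta_1,\dots,\theta_{n-1}):\partial_+M\to\mathbb T^{n-1}$ have nonzero degree, and assume that $\theta_3,\dots,\theta_{n-1}$ extend over $M$. Then
\[ \min_{\partial_+M}\cH\le\kappa-1+\frac12\Big(\frac{4\pi}{\kappa\sigma_+}\Big)^\kappa, \]
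where $\sigma_+\in(0,\infty]$ is the infimum of the lengths of those loops in $\partial_+M$ which are contractible in $M$ and have noncontractible image under $\Theta$.
\end{theorem}

Our approach is the dimension descent of Schoen and Yau \cite{SY2}. In \cite{BHHSZ,BW,BZ,WWXZ} the singular set of a slice is sent to infinity by a conformal change. In high dimensions this alters the effective dimension; for example, \cite[Theorem B]{BZ} requires it to be negative for $n\ge26$. The constants above depend on $\kappa$, so we need a descent which preserves it.

\begin{theorem}\label{descent}
Let $(X^n,g)$ be compact and oriented, possibly with boundary, and let $u>0$ and $0\le\gamma<2$. Let $1\le d\le\min\{6,n-1\}$, let $\theta:X\to\mathbb T^{n-d}$ be smooth, and let $\eps>0$. Then there are a compact oriented $d$-manifold $\Sigma$, an immersion $(\Sigma,\partial\Sigma)\to(X,\partial X)$ homologous to a regular fiber of $\theta$, and a positive function $v$ on $\Sigma$ such that
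\[ S_\Sigma\ge S_X-\eps\ \text{ on }\Sigma,\qquad \cH_{\partial\Sigma}=\cH_{\partial X}\ \text{ on }\partial\Sigma. \]
The left-hand sides refer to the induced metric, to $v$, and to the parameter $\gamma_d=\frac{2(\kappa-d)}{\kappa-d+1}$, for which $\Sigma$ again has effective dimension $\kappa$.
\end{theorem}

We never change the metric. Instead, the prescribed mean curvatures of the later $\mu$-bubbles are made infinite near the singular set, and a Hardy inequality pays for this. The proof borrows three ideas: the shielding potentials of \cite{Gromov,LUY}, the superharmonic functions concentrating on the singular set of \cite{BHHSZ,BW}, and the choice of a generic fiber avoiding the singular set of \cite{BZ}.

For the rigidity we show, in the spirit of \cite{Woolgar,HJ}, that an extremal metric is static. Varying the flat metric at infinity as well gives one more identity. It produces Killing fields, and replaces the convexity assumption in the uniqueness theorem of \cite{GSW}.

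\medskip

The article is organized as follows. Section \ref{sec descent} develops the descent and proves Theorem \ref{descent}. Section \ref{sec systolic} deduces Theorem \ref{systolic}. The inequality of Theorem \ref{main} is proved in Section \ref{sec pmt}, and the case of equality is treated in Section \ref{sec rigid}.

\section{The $\mu$-bubbles and the spectral dimension descent}\label{sec descent}

From now on $\psi=\gamma\log u$, so that $S=R_g-2\Delta\psi-2\gamma|\nabla\log u|^2$. For a function $f$ we put
\[ c(f)=\max\{2|\nabla f|-f^2,\,0\}. \]

Let $Y$ be an oriented Riemannian manifold of dimension $p+1\ge2$, possibly incomplete and with boundary, and let $u>0$ on $Y$. Let $U\Subset Y$ be open and let $\mu\in C^\infty(U)$. Suppose that $\Omega$ minimizes
\begin{equation}\label{bubble}
\int_{\partial^*\Omega\setminus\partial Y}u^\gamma-\int_\Omega\mu\,u^\gamma
\end{equation}
under changes compactly supported in $U$. We use the interior and free boundary regularity theory for the metric $u^{2\gamma/p}g$, see \cite{GJ} and \cite[Theorem 1.1]{CEL}. It states that the closure of $\partial^*\Omega\setminus\partial Y$ in $U$ is a disjoint union $\Sigma\cup\cZ$. Here $\Sigma$ is a smooth hypersurface with $\cH=\mu$, which meets $\partial Y$ orthogonally along $\partial\Sigma=\Sigma\cap\partial Y$. The set $\cZ$ is closed in $U$, is empty if $p\le6$, and otherwise has Hausdorff dimension at most $p-7$.

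Assume that $\mu$ and its ambient gradient are bounded along $\Sigma$. Let
\[ \gamma'=\tfrac4{4-\gamma}\in[1,2),\qquad\text{so that}\qquad \tfrac{\gamma'}{2-\gamma'}=\tfrac\gamma{2-\gamma}+1. \]
For a bounded continuous function $F$ on $\Sigma$ we define
\[ Q_F(\varphi)=\int_\Sigma\big(2\gamma'|\nabla\varphi|^2+(R_\Sigma-F)\varphi^2\big)+2\int_{\partial\Sigma}(H_{\partial\Sigma}-\cH_{\partial Y})\varphi^2. \]
The test functions $\varphi\in C_c^\infty(\Sigma)$ need not vanish on $\partial\Sigma$. We call $Q_F$ \emph{positive} if $Q_F(\varphi)\ge\lambda\int_\Sigma\varphi^2$ for some $\lambda>0$ and all $\varphi$.

\begin{lemma}\label{stability}
We have $Q_F\ge0$ for $F=S_Y-c(\mu)$, where $c(\mu)$ is computed in $Y$. Moreover, for any $F$ and any $C_0>0$ there is a constant $C$ such that
\begin{equation}\label{garding}
\int_\Sigma|\nabla\varphi|^2+C_0\int_{\partial\Sigma}\varphi^2\le\tfrac54Q_F(\varphi)+C\int_\Sigma\varphi^2.
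\end{equation}
\end{lemma}

\begin{proof}
The second variation of \eqref{bubble} with normal speed $e^{-\psi/2}\varphi$ gives
\begin{equation}\label{second}
\int_\Sigma J\varphi^2+\int_{\partial\Sigma}A_{\partial Y}(\nu,\nu)\varphi^2\le\int_\Sigma|\nabla\varphi-\tfrac12\varphi\nabla^\Sigma\psi|^2,
\end{equation}
where $J=|A|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)+\mu_\nu$ and $A_{\partial Y}(\nu,\nu)=H_{\partial Y}-H_{\partial\Sigma}$. By the Gauss equation and $\nabla^2\psi(\nu,\nu)=\Delta_Y\psi-\Delta_\Sigma\psi-H\psi_\nu$,
\begin{align*}
2J&=S_Y-R_\Sigma+2\Delta_\Sigma\psi+2\gamma|\nabla^Y\log u|^2+|A|^2+H^2+2H\psi_\nu+2\mu_\nu\\
&\ge S_Y-R_\Sigma+2\Delta_\Sigma\psi+2\gamma|\nabla^\Sigma\log u|^2-c(\mu).
\end{align*}
Here we used $2\gamma\ge\gamma^2$ and $H+\psi_\nu=\mu$. Insert this into twice \eqref{second} and integrate $\varphi^2\Delta_\Sigma\psi$ by parts. The resulting gradient terms are
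\[ 2|\nabla\varphi|^2+2\gamma\varphi\langle\nabla\varphi,\nabla^\Sigma\log u\rangle-\tfrac{\gamma(4-\gamma)}2\varphi^2|\nabla^\Sigma\log u|^2\le2\gamma'|\nabla\varphi|^2. \]
This proves the first claim.

The mean curvature of $\Sigma$ is bounded. Apply the divergence theorem on $\Sigma$ to $\varphi^2$ times a smooth extension of the normal of $\partial Y$. This gives, for every $\delta>0$,
\[ \int_{\partial\Sigma}\varphi^2\le\delta\int_\Sigma|\nabla\varphi|^2+C_\delta\int_\Sigma\varphi^2. \]
Hence \eqref{second} implies $\int|A|^2\varphi^2\le(1+\delta)\int|\nabla\varphi|^2+C_\delta\int\varphi^2$. Since $R_\Sigma\ge-|A|^2-C$, $H_{\partial\Sigma}$ is bounded and $2\gamma'\ge2$, we obtain \eqref{garding}.
\end{proof}

The next lemma is the key step. It shields any compact part of the singular set at the price of a \emph{bounded} potential, and can therefore be applied repeatedly.

\begin{lemma}\label{shield}
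Suppose that $Q_F$ is positive. Let $Z\subset\cZ$ be compact and let $O$ be a neighborhood of $Z$. Then there are a continuous function $\beta:U\to[0,\infty]$, smooth where it is finite, and a bounded continuous function $P\ge0$ on $\Sigma$, such that
\begin{enumerate}[(i)]
\item $\beta=\infty$ on $Z$ and $\beta=0$ outside $O$;
\item $c(\beta|_\Sigma)\le P$ on $\Sigma\cap\{\beta<\infty\}$;
\item $Q_{F+P}$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $Z\ne\emptyset$, so $p\ge7$. Embed a compact neighborhood of $\overline U$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature vector. Let $q=p-\frac52$. The constants $N>0$, $0<a<\frac14$ and $\ell\ge2$ will be fixed below, independently of the following cover.

Since $q-4>p-7$, we can cover $Z$ by finitely many Euclidean balls $B(x_i,r_i)$ with $x_i\in Z$, $r_i\le1$, and $\sum r_i^{q-4}$ arbitrarily small. We first cover $Z\cap\partial Y$ by balls centered on $\partial Y$, and then cover the remainder of $Z$, which has positive distance from $\partial Y$. Put
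\[ \rho_i=(|x-x_i|^2+r_i^2)^{1/2},\qquad w=17^{q/2}\ell^4\sum_ir_i^{q-4}\rho_i^{-q}. \]
Then $w$ is smooth on the Euclidean space, and
\begin{equation}\label{w large}
w^{1/4}\ge\ell/r_i\ge2\quad\text{on }B(x_i,4r_i).
\end{equation}
We have
\[ \Delta_\Sigma\rho_i^{-q}\le-q\rho_i^{-q-2}(p-q-2-C\rho_i)\le-N\rho_i^{-q}+C_N. \]
Let $\eta$ be the outward normal of $\partial Y$. If $x_i\in\partial Y$, then $|\langle x-x_i,\eta\rangle|\le C|x-x_i|^2$ on $\partial Y$, and so $|\partial_\eta\rho_i^{-q}|\le C\rho_i^{-q}$. The contribution of the other balls to $\partial_\eta w$ can be made arbitrarily small. Thus we can choose the cover so that $w<1$ on $U\setminus O$ and
\[ \Delta_\Sigma w\le a-Nw\ \text{ on }\Sigma,\qquad\partial_\eta w\ge-C(a+w)\ \text{ on }\partial\Sigma, \]
with $C$ independent of $N,a,\ell$.

Let $y=|\nabla^\Sigma\log(a+w)|$. Expanding $\int|\nabla\varphi-\frac12\varphi\nabla^\Sigma\log(a+w)|^2\ge0$ and integrating by parts gives the Hardy inequality
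\[ \frac14\int_\Sigma y^2\varphi^2\le\int_\Sigma|\nabla\varphi|^2+\frac12\int_\Sigma\frac{\Delta_\Sigma w}{a+w}\varphi^2-\frac12\int_{\partial\Sigma}\frac{\partial_\eta w}{a+w}\varphi^2. \]
By \eqref{garding}, there is $C_1$ independent of $N,a,\ell$ such that
\[ \int_\Sigma\Big(\frac{y^2}4+\frac{Nw}{2(a+w)}\Big)\varphi^2\le\frac54Q_F(\varphi)+C_1\int_\Sigma\varphi^2. \]
Fix $N=4C_1$. Then $\int y^2\varphi^2\le5Q_F(\varphi)$ whenever $\varphi$ is supported in $\{w\ge a\}$. Since $Q_F$ is positive, we also have $\int y^2\varphi^2\le C_2Q_F(\varphi)$ for all $\varphi$, with $C_2$ independent of $a,\ell$.

Let $\alpha$ be a smooth function of $\log(a+w)$ with $\alpha=0$ on $\{w\le a\}$, $\alpha=\frac\pi2$ on $\{w\ge1\}$, and $|\nabla^\Sigma\alpha|\le Cy/|\log a|$. We fix $a$ so small that
\[ Q_F(\varphi\sin\alpha)+Q_F(\varphi\cos\alpha)=Q_F(\varphi)+2\gamma'\int_\Sigma|\nabla^\Sigma\alpha|^2\varphi^2\le\tfrac65Q_F(\varphi). \]
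It follows that
\begin{equation}\label{hardy}
\int_\Sigma y^2\sin^2\alpha\;\varphi^2\le5Q_F(\varphi\sin\alpha)\le6Q_F(\varphi).
\end{equation}

Now mollify the function
\[ \ell\min\Big\{1,\ \min_i\big(r_i^{-1}|x-x_i|-2\big)\Big\} \]
at a scale smaller than all the $r_i$, and call the result $\phi$. Then $\phi<0$ on $Z$, and $\phi=\ell$ outside $\bigcup B(x_i,4r_i)$. By \eqref{w large}, $|\nabla\phi|\le w^{1/4}$ everywhere and $\phi=\ell$ on $\{w\le2\}$. Fix a cutoff function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Define
\[ \beta=4\chi(w)(a+w)^{1/4}\phi^{-1}\ \text{ on }\{\phi>0\},\qquad\beta=\infty\ \text{ on }\{\phi\le0\}. \]
Then (i) holds. Where $w\ge2$ and $\phi>0$, we have
\[ 2|\nabla^\Sigma\beta|\le\tfrac12\beta y+\tfrac12\beta^2\le\beta^2+\tfrac18y^2. \]
Where $1\le w\le2$, we have $2|\nabla^\Sigma\beta|\le Cy/\ell\le\frac18y^2+C_3\ell^{-2}$ with an absolute constant $C_3$. So (ii) holds with the bounded function $P=\frac18y^2\sin^2\alpha+C_3\ell^{-2}$. If $\ell$ is large, \eqref{hardy} gives $\int P\varphi^2\le\frac78Q_F(\varphi)$, which proves (iii).
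\end{proof}

For $h=(h_1,\dots,h_j):Y\to\R^j$ we put $c(h)=\sum c(h_i)$. We call $h$ \emph{admissible} if it is smooth and proper and $c(h)$ is bounded. The regular fibers of $h$ then define a class $[h]\in H_*(Y,\partial Y)$. For $j=0$, admissibility means that $Y$ is compact, and $[h]=[Y]$.

\begin{proposition}\label{step}
Let $\dim Y=d+j$ with $1\le d\le6$ and $j\ge1$. Let $h:Y\to\R^j$ be admissible and let $\eps>0$. Then there are an oriented hypersurface $Y'\subset Y$ (not necessarily a closed subset) with $\partial Y'=Y'\cap\partial Y$, a positive function $u'$ on $Y'$, and an admissible map $h':Y'\to\R^{j-1}$, such that $[h']=[h]$ in $H_d(Y,\partial Y)$ and
\[ S_{Y'}-c(h')\ge S_Y-c(h)-(j+2)\eps,\qquad\cH_{\partial Y'}=\cH_{\partial Y}. \]
The quantities on $Y'$ refer to the induced metric and to $(\gamma',u')$.
\end{proposition}

\begin{proof}
\emph{Step 1: truncation.} For $0<\delta<\frac12$ and $\Lambda>1$, let $\Lambda_0=\sqrt{\Lambda^2-1}$ and
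\[ y(x)=\big(1-\Lambda^{-1}\sqrt{1+x^2}\big)^{-1},\qquad\Phi(x)=(1+\delta)\,x\,y(x),\qquad|x|<\Lambda_0. \]
Then $0<\Phi'\le(1+\delta)y^2$ and $\Phi\to\pm\infty$ at $\pm\Lambda_0$. Suppose that
\begin{equation}\label{close}
|f-h_i|\le\delta^2,\qquad|\nabla f|\le|\nabla h_i|+\delta.
\end{equation}
Then $2|\nabla f|\le(1+\frac\delta2)f^2+c(h_i)+3\delta$, and therefore
\[ 2|\nabla\Phi(f)|-\Phi(f)^2\le(1+\delta)\,y(f)^2\big(c(h_i)+3\delta-\tfrac\delta2f^2\big). \]
The right-hand side is negative unless $|f|\le C_\delta$, and on that range $y(f)\to1$ as $\Lambda\to\infty$. So we can fix $\delta$, and then $\Lambda$, such that \eqref{close} implies
\begin{equation}\label{cost}
c(\Phi(f))\le c(h_i)+\eps\quad\text{on }\{|f|<\Lambda_0\}.
\end{equation}

\emph{Step 2: the $\mu$-bubble.} Let $Y_0=\{\max_i|h_i|<3\Lambda\}\Subset Y$. In Fermi coordinates $(x,t)$ along $\partial Y$, put
\[ f_1=h_1-\chi(x)\tau(t)\,\partial_th_1(x,0). \]
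Here $\chi$ is a compactly supported cutoff function equal to $1$ on $Y_0\cap\partial Y$, and $\tau$ is supported in $[0,\delta_1]$ with $\tau(0)=0$, $\tau'(0)=1$ and $-\delta_1\le\tau'\le1$. For small $\delta_1$ the function $f_1$ satisfies \eqref{close} with $i=1$, and $\nabla f_1$ is tangent to $Y_0\cap\partial Y$. After adding a small constant, $0$ and $\pm\Lambda_0$ are regular values of $f_1$. Let
\[ U=\{|f_1|<\Lambda_0,\ |h_i|<2\Lambda\text{ for }i\ge2\},\qquad\mu=\Phi(f_1),\qquad\Omega_0=\{f_1>0\}. \]
We minimize \eqref{bubble} in $Y_0$, with the volume term normalized to vanish for $\Omega_0$. The competitors are the sets which agree with $\Omega_0$ outside a compact subset of $\{|f_1|<\Lambda_0,\ |h_i|\le2\Lambda\text{ for }i\ge2\}$.

Near $\{f_1=\pm\Lambda_0\}$ the field $u^\gamma\nabla f_1/|\nabla f_1|$ is tangent to $\partial Y$ and has bounded divergence, while $\mu\to\pm\infty$. By the divergence theorem there is $\Lambda_1<\Lambda_0$ such that replacing any competitor $\Omega$ by $(\Omega\cup\{f_1>\Lambda_1\})\setminus\{f_1<-\Lambda_1\}$ does not increase the functional. Hence there is a minimizer $\Omega$ with $\Sigma\cup\cZ\subset\{|f_1|\le\Lambda_1\}$. By Lemma \ref{stability} and \eqref{cost}, $Q_F$ is positive for
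\[ F=S_Y-c(h_1)-2\eps. \]
If $j=1$, then $\cZ=\emptyset$, and $\Sigma$ is compact and homologous to $\{f_1=0\}$. In that case we put $Y'=\Sigma$ and $F'=F$, and go to Step 4.

\emph{Step 3: shielding.} Let $j\ge2$. Since $\dim\cZ\le d+j-8<j-1$, the image of $\cZ$ under $(h_2,\dots,h_j)$ has measure zero. Choose a generic point $(t_2,\dots,t_j)$ with $|t_i|\le\delta^2$, and put $f_i=h_i-t_i$. Then $G=\{f_2=\dots=f_j=0\}$ is a regular fiber which misses $\cZ$. It is transverse to $\partial Y$, and to $\Sigma$, $\{f_1=0\}$ and their boundaries. The smooth domains $\Omega\cap G$ and $\Omega_0\cap G$ agree outside a compact set. So $\Sigma\cap G$ is compact and homologous to the zero set of $f=(f_1,\dots,f_j)$. This set represents $[h]$, because $f-h$ is bounded.

For some $\delta_2>0$, the compact set $Z=\cZ\cap\{\max_{i\ge2}|f_i|\le\Lambda_0\}$ is the union of the sets $Z_i^\pm=Z\cap\{\pm f_i\ge2\delta_2\}$, $2\le i\le j$. Apply Lemma \ref{shield} to these sets one after another, with $O=\{\pm f_i>\delta_2\}$, each time adding the new potential to $F$. We obtain functions $\beta_i^\pm$ and $P_i^\pm$ such that $Q_{F'}$ is positive for $F'=F+\sum_i(P_i^++P_i^-)$. Define
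\begin{gather*}
Y'=\{x\in\Sigma:\ |f_i|<\Lambda_0\text{ and }\beta_i^\pm<\infty\text{ for }2\le i\le j\},\\
h_i'=\Phi(f_i)+\beta_i^+-\beta_i^-,\qquad h'=(h_2',\dots,h_j').
\end{gather*}
At every point, the nonzero summands of $h_i'$ have the same sign. Hence $(h_i')^2$ is at least the sum of their squares, and
\begin{equation}\label{new cost}
c(h_i')\le c(h_i)+\eps+P_i^++P_i^-.
\end{equation}
For the same reason, if $h'$ is bounded along a sequence in $Y'$, then so are all $\Phi(f_i)$ and $\beta_i^\pm$. A subsequence then converges in $\Sigma\cup\cZ$ to a point where these functions are finite. This point is not in $Z$, so it lies in $Y'$. Thus $h'$ is admissible. Its zero set is $\Sigma\cap G$, and near this set $h_i'=\Phi(f_i)$. Hence $[h']=[h]$ for the appropriate orientation of $Y'$.

\emph{Step 4: the new function.} Choose $\tilde F$ smooth on $Y'$ with $F'-\eps\le\tilde F\le F'$, and a smooth positive function $\varphi_0\in L^2(Y')$. By \eqref{garding}, the positive form $Q_{\tilde F}$ controls the $H^1$ norm. Take a minimizing sequence for $Q_{\tilde F}(\varphi)-2\int\varphi_0\varphi$ among compactly supported Lipschitz functions on $Y'$. We may take it nonnegative, and it is Cauchy for $Q_{\tilde F}$. Its limit $u'\ge0$ solves
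\[ -2\gamma'\Delta u'+(R_\Sigma-\tilde F)u'=\varphi_0,\qquad\gamma'\partial_\eta u'+(H_{\partial\Sigma}-\cH_{\partial Y})u'=0. \]
It is smooth, and it is positive by the strong maximum principle and the Hopf lemma. Therefore $S_{Y'}\ge F'-\eps$ and $\cH_{\partial Y'}=\cH_{\partial Y}$. With \eqref{new cost}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Let $Y\to X$ be the pullback of the covering $\R^{n-d}\to\mathbb T^{n-d}$. The lift $\tilde\theta:Y\to\R^{n-d}$ is proper and has bounded gradient. So $h=\delta\tilde\theta$ is admissible, and $c(h)\le\eps/2$ for small $\delta>0$. Apply Proposition \ref{step} $n-d$ times with total error at most $\eps/2$, and project the resulting compact manifold to $X$. Every step preserves the effective dimension.
\end{proof}

\section{Spectral systolic inequality}\label{sec systolic}

In this section we reduce Theorem \ref{systolic} to the following inequality for surfaces.

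\begin{proposition}[{\cite[Theorem 1.1]{BH1}}]\label{disk}
Let $\kappa>2$ be a real number. Let $\Sigma$ be a compact Riemannian disk and let $\psi$ be a smooth function on it with
\[ R_\Sigma-2\Delta\psi-\tfrac{\kappa-1}{\kappa-2}|\nabla\psi|^2\ge-\kappa(\kappa-1). \]
Then $2|\partial\Sigma|^\kappa\min_{\partial\Sigma}\big(H_{\partial\Sigma}+\psi_\nu-(\kappa-1)\big)<(4\pi/\kappa)^\kappa$.
\end{proposition}

Since $2/\gamma_2=\frac{\kappa-1}{\kappa-2}$, the hypothesis for $\psi=\gamma_2\log v$ reads $S_\Sigma\ge-\kappa(\kappa-1)$.

\begin{proof}[Proof of Theorem \ref{systolic}]
We may assume that $H_0=\min_{\partial_+M}\cH>\kappa-1$. Fix $\eps_0>0$ such that
\[ G(y)=\tfrac\kappa{2(\kappa-1)}\big(y^2-(\kappa-1)^2\big)-2\eps_0 \]
is positive for $y\ge H_0$, and let $l_0=\int_{H_0}^\infty dy/G(y)<\infty$. Choose a compact smooth domain $X\subset M$, with corners rounded off, which contains the $(l_0+1)$-neighborhood of $\partial_+M$. Let $0<\eps<\eps_0$. For a slice of $X$, the symbol $\partial_+$ denotes the part of its boundary mapped to $\partial_+M$.

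Applying Theorem \ref{descent} to $(\theta_3,\dots,\theta_{n-1})$ gives a compact oriented $3$-manifold $Y$ with $S_Y\ge-\kappa(\kappa-1)-\eps$ and
\[ \int_{\partial_+Y}d\theta_1\wedge d\theta_2\ne0. \]
If $n=3$ we simply take $Y=X$. Extend $d\theta_1$ and $d\theta_2$ by zero to the other components of $\partial Y$. By Poincar\'e--Lefschetz duality, the image of $H^1(Y;\R)$ in $H^1(\partial Y;\R)$ is its own annihilator for the intersection form. If both $d\theta_1$ and $d\theta_2$ annihilated it, then both would lie in it and their product would vanish. So there are $i\in\{1,2\}$ and a map $\vartheta:Y\to S^1$ with $\int_{\partial_+Y}d\theta_i\wedge d\vartheta\ne0$.

Applying Theorem \ref{descent} to $\vartheta$ gives a compact oriented surface $\Sigma$ with $S_\Sigma\ge-\kappa(\kappa-1)-2\eps$, and a circle $\Gamma\subset\partial_+\Sigma$ with $\int_\Gamma d\theta_i\ne0$. We keep only the component of $\Sigma$ containing $\Gamma$.

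We claim that $\Sigma$ is a disk. Suppose not. After passing to a connected double cover if necessary, $\Sigma$ has a second boundary component, and so there is a map $\Sigma\to S^1$ of degree one on $\Gamma$. Theorem \ref{descent} with $d=1$ then gives an arc $[0,l]$, parametrized by length and starting on $\Gamma$, and a function $v>0$ with
\[ -2\gamma_1v''/v\ge-\kappa(\kappa-1)-3\eps,\qquad\gamma_1=\tfrac{2(\kappa-1)}\kappa. \]
The function $y=-\gamma_1v'/v$ satisfies $y(0)\ge H_0$ and $y'\ge G(y)$. Hence $y(l)\ge H_0$ and $l<l_0$. So the arc ends at a point of $\partial M$ near which $X$ and $M$ agree. There $-y(l)=\cH_{\partial M}\ge-(\kappa-1)$, a contradiction.

Thus $\Gamma$ is contractible in $M$ and $|\Gamma|\ge\sigma_+$. Multiply the metric of $\Sigma$ by $\alpha^2=1+\frac{2\eps}{\kappa(\kappa-1)}$. Proposition \ref{disk} gives
\[ \alpha^{-1}H_0-(\kappa-1)\le\frac12\Big(\frac{4\pi}{\kappa\alpha\sigma_+}\Big)^\kappa, \]
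and we let $\eps\to0$.
\end{proof}

\section{Spectral positive mass theorem}\label{sec pmt}

Let $T_\rho=\{r=\rho\}\subset\cE$, with the normal pointing to infinity, and let $M_\rho=M\setminus\{r>\rho\}$. Let $\hat M\to M$ be the covering whose fundamental group is the image $\pi_1(T)/\cK$ of $\pi_1(T)$. The end $\cE$ lifts isometrically to $\hat M$, and we use the same notation for the lift. Every loop in $\hat M$ is homotopic into $\cE$, so $\hat M$ is orientable.

As in \cite{BH1}, we perturb $T_\rho$ to make its spectral mean curvature almost constant.

\begin{lemma}\label{graph}
Let $\bar{\mathfrak m}$ be the mean value of $\mathfrak m$, and let $\Delta_{g_T}f=\kappa(\bar{\mathfrak m}-\mathfrak m)$. Then $T_\rho$ and the graph $T_\rho'=\{\log r=\log\rho+\rho^{2-\kappa}f\}$ satisfy
\[ \cH_{T_\rho}=\kappa-1-\kappa\mathfrak m\rho^{-\kappa}+o(\rho^{-\kappa}),\qquad\cH_{T'_\rho}=\kappa-1-\kappa\bar{\mathfrak m}\rho^{-\kappa}+o(\rho^{-\kappa}). \]
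\end{lemma}

\begin{proof}
The area element of $T_r$, multiplied by $u^\gamma$, is $r^{\kappa-1}(1+\mathfrak mr^{-\kappa}+o(r^{-\kappa}))dA_{g_T}$. The unit normal is $r\partial_r+o(r^{-\kappa})$. Both expansions may be differentiated, and this gives the first formula.

Let $\varphi=\rho^{2-\kappa}f$. Near $T'_\rho$, the gradient and the Hessian of $\varphi$ are $O(\rho^{1-\kappa})$. Linearizing the spectral mean curvature of the level sets of $\log r-\varphi$ gives
\[ \cH_{T_\rho'}=\cH_{T_r}-r^{-2}\Delta_{g_T}\varphi+O(\rho^{2-2\kappa}). \]
Since $\kappa>2$, we have $r/\rho\to1$ on $T'_\rho$ and $\rho^{2-2\kappa}=o(\rho^{-\kappa})$. The second formula follows.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{main}]
The homomorphisms $\pi_1(T)\to\mathbb Z$ which vanish on $\cK$ define classes in $H^1(\hat M;\mathbb Z)$, and they form a lattice of rank at least $n-3$. So there is a linear covering map $\Theta:T\to\mathbb T^{n-1}$ whose last $n-3$ components extend from $\cE$ over $\hat M$.

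Apply Theorem \ref{systolic} to the part of $\hat M$ inside $T'_\rho$, with $\partial_+=T_\rho'$. Every loop in the definition of $\sigma_+$ represents a nonzero element of $\cK$, so $\sigma_+\ge(1-o(1))\rho\sigma$. Letting $\rho\to\infty$ and using Lemma \ref{graph}, we find
\[ -\kappa\bar{\mathfrak m}\le\frac12\Big(\frac{4\pi}{\kappa\sigma}\Big)^\kappa, \]
which is \eqref{ineq}.
\end{proof}

\section{The case of equality}\label{sec rigid}

We write $O_j(r^{-a})$ for a tensor on $\cE$ which is $O(r^{-a})$ together with $j$ covariant derivatives, and we put $r=r_0$ on $M\setminus\cE$. Fix $\tau$ with $\max\{2,\kappa/2\}<\tau<\kappa$. Let
\[ b=u^{2-\gamma},\qquad dv_u=u^\gamma dv_g,\qquad da_u=u^\gamma dA_g,\qquad Lz=-u^{-\gamma}\Div(u^\gamma\nabla z)+\kappa z. \]
Note that $u^\gamma=b^k$. The \emph{energy} of $z$ is $\int_M(|\nabla z|^2+z^2)\,dv_u+\int_{\partial M}z^2\,da_u$.

\begin{lemma}\label{linear}
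Let $\frac{\kappa-1}2<a<\kappa$. There are $\eps_0,C>0$ with the following property. Let $q$ and $f$ be smooth, with $|q|\le\eps_0$, $|f|\le r^{-a}$, and $\operatorname{supp}f\setminus\cE$ bounded. Then the problem
\[ (L+q)z=f\ \text{ in }M,\qquad z_\nu+z=0\ \text{ on }\partial M \]
has a smooth solution of finite energy with $|z|\le Cr^{-a}$. The constants are uniform over all data for which $g-\bar g$ and $u/\bar u-1$ are $O_1(r^{-\kappa})$ with uniform bounds.
\end{lemma}

\begin{proof}
Since $f\in L^2(dv_u)$, the Lax--Milgram theorem gives a solution. We have $Lr^{-a}=((\kappa-a)(1+a)+o(1))r^{-a}$ and $L1=\kappa$. Hence, for $r_1$ large and $\eps_0$ small, $w=\min\{r^{-a},r_1^{-a}\}$ satisfies $(L+q)w\ge C^{-1}r^{-a}$ weakly, and $w_\nu+w\ge0$. By completeness we may test with the finite energy functions $(\pm z-Cw)_+$. This shows that they vanish.
\end{proof}

Fix a cutoff function $\chi$, supported in $\cE$ and equal to $1$ for large $r$. Then $L(\chi r)=O_1(r^{1-\kappa})$. Lemma \ref{linear} and the Schauder estimates give a function $V$ such that $V-\chi r$ has finite energy and
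\begin{equation}\label{V}
LV=0,\qquad V_\nu+V=0\ \text{ on }\partial M,\qquad V=r+O_2(r^{1-\kappa})\ \text{ on }\cE.
\end{equation}
Testing with the negative part of $V$ shows that $V\ge0$. By the strong maximum principle and the Hopf lemma, $V>0$. We put
\[ W=Vu^\gamma,\qquad\cR=\Ric-V^{-1}\nabla^2V-kb^{-1}\nabla^2b+\kappa g. \]

\begin{lemma}
For every variation of $(g,u)$ and every compact smooth domain $\Omega$,
\begin{equation}\label{FV}
\begin{split}
&\int_\Omega V\dot S\,dv_u+2\int_{\partial\Omega}V\dot\cH\,da_u\\
&\quad=\int_\Omega V\big(2\langle\nabla\log\tfrac Vb,\nabla\dot\psi\rangle-\langle\cR,\dot g\rangle\big)dv_u+\int_{\partial\Omega}\langle V_\nu g-VA,\dot g\rangle\,da_u.
\end{split}
\end{equation}
In the last integral all tensors are restricted to $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $X$ be the tangential part of $\dot g(\nu,\cdot)$. The standard variation formulas give
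\begin{align*}
\dot S={}&\Div(\Div\dot g-\nabla\tr\dot g)-\langle\Ric,\dot g\rangle+2\Div(\dot g\nabla\psi)-\langle\nabla\tr\dot g,\nabla\psi\rangle\\
&+\tfrac2\gamma\dot g(\nabla\psi,\nabla\psi)-2\Delta\dot\psi-\tfrac4\gamma\langle\nabla\psi,\nabla\dot\psi\rangle,\\
2\dot\cH={}&(d\tr\dot g-\Div\dot g)(\nu)-\Div_{\partial\Omega}X-\langle A,\dot g\rangle-2X\psi-\dot g(\nu,\nu)\psi_\nu+2\dot\psi_\nu.
\end{align*}
If $\gamma=0$, the terms containing $\psi$ are absent. Multiply by $W$ and integrate by parts. The interior coefficient of $\dot g$ is
\[ \nabla^2W-W\Ric-dW\otimes d\psi-d\psi\otimes dW+\tfrac2\gamma W\,d\psi\otimes d\psi-\Div(u^\gamma\nabla V)g, \]
which equals $-W\cR$ because $LV=0$. The boundary terms containing $\dot g$ add up to $\langle(W_\nu-W\psi_\nu)g-WA,\dot g\rangle$. The terms containing $\dot\psi$ add up to $2\int_\Omega\langle\nabla W-\frac2\gamma W\nabla\psi,\nabla\dot\psi\rangle$, and $\log W-\frac2\gamma\psi=\log\frac Vb$.
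\end{proof}

The next proposition is proved by cutting off a variation near infinity and correcting it conformally, cf. \cite{ACG}.

\begin{proposition}\label{static}
Suppose that equality holds in Theorem \ref{main}. Then $\cR=0$, and $\Div(W\nabla\log\frac Vb)=0$ if $\gamma>0$. Moreover, if $\xi$ is a parallel $1$-form on $T$ whose periods vanish on $\cK$, then
\begin{equation}\label{flux}
\lim_{\rho\to\infty}\int_{T_\rho}\langle V_\nu g-VA,\,r^2\xi\otimes\xi\rangle\,da_u=0.
\end{equation}
\end{proposition}

\begin{proof}
For small $|s|$, let $g_s=g+s\dot g$ and $u_s=u\exp(s\varphi)$. Here $\varphi$ and $\dot g-\chi r^2\xi\otimes\xi$ are compactly supported in the interior of $M$. Then $g_s$ is asymptotic to the cusp $\bar g_s$ over the flat metric $g_T+s\,\xi\otimes\xi$, whose volume we denote by $|T|_s$. By the assumption on $\xi$, the number $\sigma$ does not depend on $s$.

\emph{Step 1: a renormalized mass.} For any pair $(g',u')$ we put
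\[ D'=S'+\kappa(\kappa-1),\qquad e'(\rho)=2\rho^\kappa\int_T(\kappa-1-\cH'_{T_\rho})\,dA_{g_T}. \]
For $(g_s,u_s)$ we write $D_s$ and $e_s$. Then $D_0\ge0$, and $e_0(\rho)\to\frac{2-\gamma}2E$ by Lemma \ref{graph}. If $g'-\bar g_s$ and $u'/\bar u-1$ are $O_2(r^{-\kappa})$, we claim that
\begin{equation}\label{slab}
e'(\rho_2)-e'(\rho_1)-\int_{\{\rho_1\le r\le\rho_2\}}VD'\,dv_u=O(\rho_1^{-\kappa}).
\end{equation}
Indeed, $D'$ and $\cH'-(\kappa-1)$ agree with their linearizations at $(\bar g_s,\bar u)$ up to $O(r^{-2\kappa})$, and $V\,dv_u=(1+O(r^{-\kappa}))r^{\kappa-1}dr\,dA_{g_T}$. The linear terms cancel by \eqref{FV} for the cusp with $V=r$, where the right-hand side of \eqref{FV} vanishes.

Near infinity, $g_s-\bar g_s$ and $u_s$ do not depend on $s$. So for $(g_s,u_s)$ the $s$-derivatives of these errors obey the same bounds. It follows that
\[ \cM(s)=\lim_{\rho\to\infty}\Big(e_s(\rho)-\int_{M_\rho}V(D_s-D_0)\,dv_u\Big) \]
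exists, with convergence in $C^2$ with respect to $s$. We have $\cM(0)=\frac{2-\gamma}2E$ and
\begin{equation}\label{M prime}
\cM'(0)=-\lim_{\rho\to\infty}\Big(\int_{M_\rho}V\dot S\,dv_u+2\int_{T_\rho}V\dot\cH\,da_u\Big).
\end{equation}

\emph{Step 2: a competitor.} Let $\chi_\rho$ be a fixed cutoff function of $r/\rho$, equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. Put
\[ g'=\chi_\rho g_s+(1-\chi_\rho)\bar g_s,\qquad u'=\chi_\rho u_s+(1-\chi_\rho)\bar u,\qquad f=D'-\chi_\rho D_0\le D'. \]
The function $f$ has compact support. Apply \eqref{slab} on $\{\rho\le r\le2\rho\}$. The integral of $VD'$ over this set is $-e_s(\rho)+o(1)$, and that of $VD_0\ge0$ is $o(1)$. Therefore
\begin{equation}\label{f limit}
-\int_MVf\,dv_u\to\cM(s)\quad\text{as }\rho\to\infty.
\end{equation}
Let $L'$ and $dv'$ be the operator and the weighted measure of $(g',u')$, and let $\eps=|s|+\rho^{\tau-\kappa}$. On every exact cusp we have $D=0$ and $Lr=0$. It follows that
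\begin{equation}\label{small}
|f|\le C\eps r^{-\tau},\qquad|L'V|\le C\eps r^{1-\tau},\qquad dv'=\tfrac{|T|_s}{|T|}\big(1+O(\eps r^{-\tau})\big)dv_u.
\end{equation}
Moreover, $L'V$ vanishes outside the union of $\cE$ and a fixed compact set. Let $c_\kappa=\frac{4(\kappa-1)}{\kappa-2}$. For small $\eps$, Lemma \ref{linear} gives $z$ with
\[ c_\kappa L'z+f(1+z)=0,\qquad z_\nu+z=0\ \text{ on }\partial M,\qquad|z|\le C\eps r^{-\tau}. \]
Define $\tilde g=(1+z)^{4/(\kappa-2)}g'$ and $\tilde u^{2-\gamma}=(1+z)^{2/(\kappa-2)}(u')^{2-\gamma}$. The metric $\tilde g$ is complete. Under this change, $S$ and $\cH$ transform like the scalar and mean curvatures in dimension $\kappa$, with the weighted Laplacian in place of $\Delta$. Bernoulli's inequality therefore gives
\begin{align*}
(1+z)^{\frac{\kappa+2}{\kappa-2}}\big(\tilde S+\kappa(\kappa-1)\big)&\ge c_\kappa L'z+D'(1+z)\ge0,\\
(1+z)^{\frac\kappa{\kappa-2}}(\tilde\cH+\kappa-1)&\ge\tfrac{c_\kappa}2(z_\nu+z)+(\cH+\kappa-1)(1+z)\ge0.
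\end{align*}
So $(\tilde g,\tilde u)$ satisfies \eqref{hyp}.

\emph{Step 3: the mass of the competitor.} For $r\ge2\rho$ we have $L'z=0$ on an exact cusp. Separation of variables gives $z=z_0r^{-\kappa}+O_2(r^{-\kappa-2})$ with $z_0\in C^\infty(T)$. In the coordinate $\tilde r=r\big(1-\frac2{\kappa(\kappa-2)}z_0r^{-\kappa}\big)$, the pair $(\tilde g,\tilde u)$ satisfies Definition \ref{ah} with mass aspect function $\frac{2(\kappa^2-1)}{\kappa(\kappa-2)}z_0$.

The functions $V$ and $z$ have finite energy off $\cE$ and satisfy the same boundary condition. So in Green's formula only the end $\cE$ contributes. Using \eqref{small} and $2\tau>\kappa$, we obtain
\begin{align*}
\tfrac{2-\gamma}2\tilde E&=c_\kappa(\kappa+1)\int_Tz_0\,dA_{g_T+s\xi\otimes\xi}=c_\kappa\int_M(VL'z-zL'V)\,dv'\\
&=-\tfrac{|T|_s}{|T|}\int_MVf\,dv_u+O(\eps^2).
\end{align*}
By \eqref{ineq} for the competitor and equality for $(g,u)$, we have $\tilde E/|T|_s\ge E/|T|$. Letting $\rho\to\infty$ and using \eqref{f limit} gives $\cM(s)\ge\cM(0)-Cs^2$ for both signs of $s$. Hence $\cM'(0)=0$.

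Finally we combine \eqref{M prime} with \eqref{FV}. The variations with $\xi=0$ give the two differential equations, and then the variation $\dot g=\chi r^2\xi\otimes\xi$ gives \eqref{flux}.
\end{proof}

The following lemma is a weighted form of the splitting arguments of \cite{Kasue,CG}.

\begin{lemma}\label{split}
Let $(M,g,u)$ satisfy Definition \ref{ah} and \eqref{hyp}. Let $V$ be any positive function which satisfies \eqref{V} and $\cR=0$. If $\partial M\ne\emptyset$ or $M\setminus\cE$ is unbounded, then conclusion (a) of Theorem \ref{main} holds, and $V$ is the radial coordinate of the cusp.
\end{lemma}

\begin{proof}
Let $\Delta_W=W^{-1}\Div(W\nabla\,\cdot\,)$. Suppose that $t$ is smooth with $|\nabla t|=1$, and put $y=\Delta_Wt$. The Bochner formula, $\cR=0$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{riccati}
\partial_ty=\kappa-|\nabla^2t|^2-(\partial_t\log V)^2-k(\partial_t\log b)^2\le\kappa-\tfrac{y^2}\kappa\le2(\kappa+y).
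\end{equation}
As usual, the resulting comparison inequalities for distance functions hold weakly across the cut locus.

Along a sequence $\rho\to\infty$, the functions $\log\rho-\dist(\cdot,T_\rho)$ converge locally uniformly to a $1$-Lipschitz function $\beta$. It satisfies $\beta=\log r+o(1)$ on $\cE$, and $\beta\le C-\dist(\cdot,\cE)$ off $\cE$. From every point there issues a ray along which $\beta$ grows with unit speed. Let $\beta_0=\max_{\partial M}\beta$, or $\beta_0=-\infty$ if $\partial M=\emptyset$. The set $G=\{\beta>\beta_0\}$ is connected. For large $\rho$, shortest paths from a given compact subset of $G$ to $T_\rho$ avoid $\partial M$.

For $t=\dist(\cdot,T_\rho)$ on $M_\rho$, the initial value of $\kappa+y$ is $O(\rho^{-\kappa})$. So \eqref{riccati} gives $\kappa+y\le C\rho^{-\kappa}e^{2t}$, which is $O(\rho^{2-\kappa})$ on compact subsets of $G$. Hence $\Delta_W\beta\ge\kappa$ in $G$.

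If $\partial M\ne\emptyset$, put $\beta_-=\beta_0+\dist(\cdot,\partial M)$. The initial value of $y$ is now $-\cH-V_\nu/V\le\kappa$. If $\partial M=\emptyset$, the rays issuing from a divergent sequence in $M\setminus\cE$ subconverge to a line $c$ with $\beta(c(t))=t$, and we put $\beta_-=\lim_{t\to-\infty}(t+\dist(\cdot,c(t)))$. In both cases \eqref{riccati} gives $\Delta_W\beta_-\le\kappa$. Also $\beta_-\ge\beta$, with equality along a ray. By the strong maximum principle, $\beta_-=\beta$ in $G$.

Thus $\beta$ is smooth in $G$ with $\Delta_W\beta=\kappa$, and the first inequality in \eqref{riccati} is an equality for $t=\beta$. This means that
\[ \nabla^2\beta=g-d\beta^2,\qquad\partial_\beta\log V=1,\qquad k\,\partial_\beta\log b=k. \]
So $G=(\beta_0,\infty)\times\Sigma$ with $g=d\beta^2+e^{2\beta}g_\Sigma$. If $\beta_0$ is finite, the $\beta$-lines end orthogonally on $\partial M$, because $\beta-\beta_0$ is the distance to $\partial M$. Then $\overline G=[\beta_0,\infty)\times\Sigma$ is open and closed, and hence equals $M$.

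Finally, $\beta-\log r$ tends to zero and has bounded Hessian, so its gradient tends to zero. Comparing the level sets of $\beta$ and $r$ at infinity shows that $(\Sigma,g_\Sigma)$ is isometric to $(T,g_T)$ and that $\cK=0$. The asymptotics of $V$ and $b$ give $V=e^\beta$, and $b=e^\beta$ if $\gamma>0$.
\end{proof}

\begin{proof}[Proof of the rigidity in Theorem \ref{main}]
By Proposition \ref{static} and Lemma \ref{split}, we may assume that $\partial M=\emptyset$ and that $M\setminus\cE$ is bounded. We have to prove (b).

The function $V$ now has a positive minimum, so its lift to $\hat M$ is not the radial coordinate of a complete cusp. By Lemma \ref{split}, $\hat M\setminus\cE$ is bounded, and hence $\hat M=M$. Thus $M$ is orientable and $\pi_1(M)=\pi_1(T)/\cK$. Moreover $\cK\ne0$, since otherwise the volume form of $T$ would extend to a closed form on $M_\rho$, contradicting Stokes' theorem. If $\gamma>0$, then $\log\frac Vb$ is $\Delta_W$-harmonic and tends to zero, so $b=V$. For every $\gamma$ we therefore have $u^\gamma=V^k$ and
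\begin{equation}\label{static eq}
V\Ric=(k+1)\nabla^2V-\kappa Vg,\qquad\Delta V+kV^{-1}|\nabla V|^2=\kappa V.
\end{equation}

\emph{Step 1: Killing fields.} Let $\xi$ be as in Proposition \ref{static}. There is a closed $1$-form $\omega_0$ on $M$ which equals $\xi$ for large $r$. By Lemma \ref{linear} and the Schauder estimates, the equation
\[ Lz=V^{-k-1}\Div(V^{k+2}\omega_0)=O_1(r^{-\kappa}) \]
has a solution $z=O_2(r^{-\tau})$. The closed form $\omega=\omega_0+d(z/V)$ satisfies
\[ \Div(V^{k+2}\omega)=0,\qquad\alpha:=V\omega=r\xi+O_1(r^{-\tau}). \]
We identify vectors and $1$-forms by $g$. Let $X=V^2\omega$ and
\[ B=\tfrac1{2V}\mathcal L_Xg=V\nabla\omega+dV\otimes\omega+\omega\otimes dV. \]
Then $B=O(r^{-\tau})$ and $\tr B=-k\langle\nabla V,\omega\rangle$. Locally $\omega=d\theta$ and $B=\nabla^2(V\theta)-\theta\nabla^2V$, so that
\[ \Div B=d\tr B+\big((\Delta V)g-\nabla^2V+V\Ric\big)(\omega,\cdot). \]
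By \eqref{static eq} this becomes $\Div(V^kB)=kV^{k-1}\langle\nabla V,\omega\rangle\,dV$. Pairing with $X$ and integrating, we obtain a Reilly type identity (cf. \cite{LX}):
\begin{equation}\label{reilly}
\int_{M_\rho}V^{k+1}\big(|B|^2+k\langle\nabla V,\omega\rangle^2\big)dv_g=\int_{T_\rho}V^{k+1}B(\alpha,\nu)\,dA_g.
\end{equation}

The measure $V^{k+1}dA_g$ on $T_\rho$ has total mass $O(\rho^\kappa)$, so terms of size $O(\rho^{-2\tau})$ do not contribute to the limit. If $\alpha^\top$ is the tangential part of $\alpha$, then
\[ B(\alpha,\nu)=\alpha(\nu)B(\nu,\nu)+\alpha^\top\big(\alpha(\nu)\big)+(V^{-1}V_\nu g-A)(\alpha^\top,\alpha^\top). \]
Both $\alpha(\nu)$ and $V^{-k-1}\Div_{T_\rho}(V^{k+1}\alpha^\top)$ are $O(\rho^{-\tau})$. So the first term is negligible, and so is the second after integration by parts. In the third term we may replace $\alpha^\top$ by $r\xi$, because $V^{-1}V_\nu g-A=O(\rho^{-\kappa})$. By \eqref{flux}, the right-hand side of \eqref{reilly} tends to zero. Hence $X$ is a Killing field, and $X(V)=0$ if $k>0$.

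If $k=0$, then $X$ commutes with $L$. So $L(X(V))=0$, while $X(V)=O(r^{2-\tau})\to0$, and again $X(V)=0$. The equations $B=0$ and $X(V)=0$ imply that $\omega$ and $X$ are parallel for the metric $V^{-2}g$.

\emph{Step 2: the universal cover.} Let $j=n-1-\operatorname{rank}\cK$. Apply Step 1 to an orthonormal basis $\xi_1,\dots,\xi_j$ of the parallel forms vanishing on $\cK$. The resulting Killing fields $X_i$ are complete and commute. The functions $\omega_i(X_l)$ are constant, and equal $\delta_{il}$ by the asymptotics. On the universal cover, write $\omega_i=d\theta_i$ and $Y=\{\theta_1=\dots=\theta_j=0\}$. The flows of the $X_i$ give
\[ \tilde M=Y\times\R^j,\qquad g=g_Y+V^2|d\theta|^2. \]
Here $Y$ is complete and simply connected, $\dim Y=1+\operatorname{rank}\cK$, and $V$ is a function on $Y$.

Suppose that $\cK$ has rank two. For large $\rho$, the set $\{V\le\rho\}$ is a deformation retract of $M$, and is bounded by a graph over $T$. Its preimage $Y_\rho\times\R^j$ is simply connected, and has connected boundary with fundamental group $\cK$. So $Y_\rho$ is a simply connected $3$-manifold bounded by a torus. This is impossible: two curves on the torus which meet once would bound disks whose transverse intersection is a compact $1$-manifold with a single boundary point.

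Hence $\cK\cong\mathbb Z$, $j=n-2$, and $Y$ is a surface. By \eqref{static eq}, the Hessian of $V$ on $Y$ is a multiple of $g_Y$, and more precisely
\[ 2V\nabla_Y^2V=\big(\kappa V^2-(\kappa-2)|\nabla V|^2\big)g_Y. \]
Let $V$ attain its minimum $V_0$ at $o\in Y$. Along every unit speed geodesic from $o$, the gradient of $V$ is tangential and $2VV''+(\kappa-2)(V')^2=\kappa V^2$. Therefore $V=V_0\cosh^{2/\kappa}(\kappa s/2)$. This function is strictly increasing, so all these geodesics are minimizing and $\exp_o$ is a diffeomorphism. The distance circles have geodesic curvature $V''/V'$, whence
\[ g_Y=ds^2+\big(V'(s)/V''(0)\big)^2d\vartheta^2. \]
With $y=V_0\theta$, the metric of $\tilde M$ is $g_{HM}$. If $\gamma>0$, then $u^{2-\gamma}=V$ shows that $u$ is a constant multiple of $u_{HM}$.

The deck transformations preserve $V$, the forms $d\theta_i$ and the orientation, so they are screw motions. They act freely and cocompactly on the axis $\{o\}\times\R^{n-2}$, so their translation parts form a lattice. Thus $M$ is a Horowitz--Myers soliton.
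\end{proof}

\end{document}
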